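\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{prior}{Theorem}
\renewcommand{\theprior}{\Alph{prior}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Sl}{\mathbb S_\lambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\ds}{\widetilde{d\sigma_\lambda}}
\newcommand{\sg}{\mathfrak s}

\title[The endpoint inequality for discrete spherical averages]
{The endpoint $\ell^p$-improving inequality for discrete spherical averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A_\lambda$ be the average over the set $\Sl$ of points of $\Z^d$ of length $\lambda$. For $d\ge5$ we prove
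\[
\|A_\lambda\|_{\ell^p\to\ell^{p'}}\le C_d\,\lambda^{d(1-\frac2p)},\qquad \tfrac{d+2}d\le p\le2 .
\]
The range is sharp, the endpoint is of strong type, and the constant depends only on the dimension. The same holds for $d=4$ when $4\nmid\lambda^2$. Han and Yang recently obtained this range with a loss of $\lambda^\epsilon$. More generally, we determine $\|A_\lambda\|_{\ell^p\to\ell^r}$ up to dimensional constants for all $p\le r$, all radii and all $d\ge4$. The proof combines a regrouping of the circle method approximation to the multiplier with bounds from incidence geometry.
\end{abstract}

\maketitle

\section{Introduction}

Averaging over a curved hypersurface raises the integrability of a function. For spheres in $\R^d$ the exact gain has been known for fifty years. This paper finds the exact gain for spheres in the integer lattice, in dimensions four and higher.

The model is the following endpoint theorem for the average $\mathcal A_1$ over the unit sphere of $\R^d$.

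\begin{prior}[Littman \cite{L}, Strichartz \cite{S}]
For $d\ge2$, the operator $\mathcal A_1$ maps $L^{(d+1)/d}(\R^d)$ to $L^{d+1}(\R^d)$.
\end{prior}

On the lattice, put $\Sl=\{x\in\Z^d:|x|=\lambda\}$ and
\[
A_\lambda f(x)=|\Sl|^{-1}\sum_{y\in\Sl}f(x-y).
\]
Let $\Lambda_d$ be the set of $\lambda>0$ with $\lambda^2\in\N$, where for $d=4$ we also require $4\nmid\lambda^2$. Magyar, Stein and Wainger \cite{MSW} proved that $\sup_\lambda|A_\lambda f|$ is bounded on $\ell^p$ for $d\ge5$ and $p>\frac d{d-2}$, and Ionescu \cite{I} treated the endpoint. For a single radius, the question is when $\|A_\lambda\|_{p\to p'}$ has the size $\lambda^{d(1-2/p)}$ predicted by Euclidean scaling. A point mass shows that $p\ge\frac{d+2}d$ is necessary. The first positive result is due to Kesler and Lacey and, independently and with a loss of $\lambda^\epsilon$, to Hughes \cite{H2}.

\begin{prior}[Kesler, Lacey \cite{KL}]\label{t:KL}
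Let $d\ge4$, $\lambda\in\Lambda_d$ and $\frac{d+1}{d-1}<p\le2$. Then $\|A_\lambda\|_{p\to p'}\le C\lambda^{d(1-2/p)}$, where $C$ depends on $d$, $p$ and the number of distinct primes dividing $\lambda^2$.
\end{prior}

The full range was reached recently, at the price of a small power of $\lambda$.

\begin{prior}[Han, Yang \cite{HY}]\label{t:HY}
Let $d\ge4$, $\lambda\in\Lambda_d$ and $\frac{d+2}d\le p\le2$. Then $\|A_\lambda\|_{p\to p'}\le C_{d,p,\epsilon}\lambda^{d(1-2/p)+\epsilon}$ for every $\epsilon>0$.
\end{prior}

Neither bound is uniform in the radius. To our knowledge, uniform bounds with $p<2$ were available only for $d\ge5$ and $p>\frac d{d-2}$, where they follow from maximal inequalities \cite{H2,KLM2}. Our main result has no loss of any kind, and covers every pair of exponents.

\begin{theorem}\label{t:main}
Let $d\ge4$ and $\lambda\in\Lambda_d$. For all $1\le p\le r\le\infty$,
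\begin{equation}\label{e:main}
\|A_\lambda\|_{p\to r}\simeq\lambda^{-d(\frac1p-\frac1r)}+|\Sl|^{-\frac1p}+|\Sl|^{-\frac1{r'}},
\end{equation}
with implied constants that depend only on $d$. In particular,
\[
\|A_\lambda\|_{p\to p'}\simeq\lambda^{d(1-\frac2p)},\qquad\tfrac{d+2}d\le p\le2 .
\]
\end{theorem}

The second statement follows from the first because $|\Sl|\gtrsim\lambda^{d-2}$. The radii excluded in dimension four reduce to those in $\Lambda_4$; see \S\ref{s:comp}. In terms of the local averages $\langle f\rangle_{Q,p}=|Q|^{-1/p}\|f\one_Q\|_p$, we get the scale free inequality of \cite{KL} on the largest possible triangle, boundary included.

\begin{corollary}
Let $d\ge4$, and let $(1/p_1,1/p_2)$ lie in the closed triangle with vertices $(0,1)$, $(1,0)$ and $(\frac d{d+2},\frac d{d+2})$. If $\lambda\in\Lambda_d$ and $f_1,f_2$ are supported in a cube $Q$ of side $3\lambda$, then
\[
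|\langle A_\lambda f_1,f_2\rangle|\le C_d\,\langle f_1\rangle_{Q,p_1}\langle f_2\rangle_{Q,p_2}|Q|.
\]
\end{corollary}

Indeed, on this triangle the first term of \eqref{e:main}, with $p=p_1$ and $r'=p_2$, dominates the other two.

We reach the endpoint by going past it for indicator functions. For finite $E,F\subset\Z^d$ write
\[
I(E,F)=|\{(y,z)\in E\times F:|y-z|=\lambda\}|,\qquad X=|E||F|,\qquad D=\lambda^{-2d}X .
\]

\begin{theorem}\label{t:sets}
For each $d\ge4$ there is a $\delta>0$ with this property. If $\lambda\in\Lambda_d$, and $E,F$ lie in a cube of side $3\lambda$, with $|E|\le|F|$, then
\begin{equation}\label{e:sets}
I(E,F)\lesssim\min\{|F|,\,|\Sl||E|\}+|\Sl|\,\lambda^dD^{\frac d{d+2}+\delta}.
\end{equation}
\end{theorem}

The first term is the count for a disjoint union of spheres and their centers. Apart from it, the critical exponent $\frac d{d+2}$ is exceeded, and the gain $\delta$ lets us sum over level sets.

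As in \cite{HY}, large sets are treated by the circle method and small sets by geometry. For large sets we start from Magyar's approximation \cite{M} and split it into low and high parts, following \cite{KL,H2} and ultimately Bourgain \cite{B1}. From Kesler, Lacey and Mena \cite{KLM1,KLM2} we take the use of Bourgain's moment bounds for divisor sums \cite{B2}, and the absorption of the part of the low kernel that lies on $\Sl$. The latter is also used in \cite{HY}.

What is new is the place where the multiplier is cut. In \cite{KL,HY} it is cut at modulus $N$, and the high part is bounded by about $N^{(3-d)/2}$ times a divisor sum of $\lambda^2$. We first collect the terms that repeat a given frequency, and then cut. A lattice point count in $\R^{d+1}$ removes the dependence on the divisors of $\lambda^2$, and gains a further power of $N$. That power is indispensable when $d=4$. This is done in \S\ref{s:dec}.

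For small sets we need a power saving over Theorem~\ref{t:HY}. In \S\ref{s:inc} we obtain it from the theorems of Fox, Pach, Sheffer, Suk and Zahl \cite{FPSSZ}, applied to random subsets. For $d=4$ the resulting bound is Mudgal's \cite{Mu}, and it appears in \cite{HY} as well. The two parts are combined in \S\ref{s:proof}. The last section has some complements, including a partial result in dimension three, where the full problem remains open.

\section{Decomposition}\label{s:dec}

Implied constants may depend on $d$ and on auxiliary parameters such as $\epsilon,\eta,k$, but never on $\lambda$. Estimates involving $\epsilon$ hold for all small $\epsilon>0$, whose value may change from line to line. The letter $\varpi$ denotes a prime, $\tau$ is the divisor function, and $e(t)=e^{2\pi it}$. In this section $d\ge4$ and $\lambda\in\Lambda_d$.

Consider the multiplier
\[
a_\lambda(\xi)=\lambda^{2-d}\sum_{x\in\Sl}e(-x\cdot\xi),\qquad \xi\in\mathbb T^d .
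\]
Let $d\sigma_\lambda$ be the rotation invariant measure of mass $\pi^{d/2}/\Gamma(d/2)$ on the sphere of radius $\lambda$ in $\R^d$. Its Fourier transform satisfies $|\ds(\xi)|\lesssim(1+\lambda|\xi|)^{(1-d)/2}$. The Ramanujan sums $c_q(n)=\sum_{a\in\Z_q^\times}e(an/q)$ are multiplicative in $q$, and $|c_q(n)|\le(q,n)$. Set
\[
K(q,\ell)=q^{-d}\sum_{x\in\Z_q^d}c_q(|x|^2-\lambda^2)\,e(x\cdot\ell/q),\qquad q\in\N,\ \ell\in\Z^d .
\]
The Gauss sum estimate and the Chinese remainder theorem give
\begin{gather}
|K(q,\ell)|\le2^{d/2}q^{1-d/2},\label{e:gauss}\\
K(jq,j\ell)=K(j,0)K(q,\ell)\qquad\text{if }(j,q)=1.\label{e:mult}
\end{gather}
For $q=2^iq_1$ with $q_1$ odd, let $\rho(q)=\sqrt{2^i(q_1,\lambda^2)}$. We quote the Kloosterman refinement from Magyar \cite{M}. See also \cite{H1}, and \cite[\S3]{HY} for the present normalization.

\begin{lemma}[Magyar]\label{l:magyar}
There is a fixed smooth function $\Phi$, supported in $[-\frac14,\frac14]^d$ and equal to one on $[-\frac18,\frac18]^d$, such that uniformly in $\xi$,
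\begin{equation}\label{e:magyar}
a_\lambda(\xi)=\sum_{q\le\lambda}\sum_{\ell\in\Z^d}K(q,\ell)\Phi(q\xi-\ell)\,\ds(\xi-\ell/q)+O\bigl(\lambda^{\frac{3-d}2+\epsilon}\bigr).
\end{equation}
Moreover, for all $q$ and $\ell$,
\begin{equation}\label{e:weil}
|K(q,\ell)|\lesssim q^{\frac{1-d}2+\epsilon}\rho(q).
\end{equation}
\end{lemma}

Let $\mathcal T$ be the set of positive integers whose odd part divides $\lambda^2$. Then
\begin{equation}\label{e:T}
\rho(q)\le\sum_{t\in\mathcal T,\ t\mid q}t^{1/2},\qquad
\sum_{t\in\mathcal T}t^{-1/2}\lesssim\lambda^\epsilon,\qquad
|\mathcal T\cap[1,2d\lambda]|\lesssim\lambda^\epsilon .
\end{equation}

\begin{lemma}\label{l:sing}
The quantity $\sg=\sum_{j\ge1}|K(j,0)|$ satisfies $\sg\ge1$ and
\begin{equation}\label{e:sing}
\lambda^{d-2}\sg\lesssim|\Sl|\lesssim\lambda^{d-2+\epsilon}.
\end{equation}
Also, for $1\le J\le\lambda$,
\begin{equation}\label{e:tail}
\sum_{j>J}|K(j,0)|\lesssim\lambda^\epsilon J^{\frac{3-d}2}.
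\end{equation}
\end{lemma}

\begin{proof}
We have $K(1,0)=1$. For $d\ge5$, \eqref{e:gauss} gives $\sg\lesssim1$, and $|\Sl|\simeq\lambda^{d-2}$ is classical \cite{G}. Let $d=4$. For odd $j$, evaluating the Gauss sums gives $K(j,0)=j^{-2}c_j(\lambda^2)$. By \eqref{e:gauss} and \eqref{e:mult}, powers of two contribute a bounded factor to $\sg$. Hence
\[
\sg\lesssim\sum_j(j,\lambda^2)j^{-2}\lesssim\sum_{t\mid\lambda^2}t^{-1}=\frac{|\Sl|}{8\lambda^2},
\]
by Jacobi's four square theorem. This proves \eqref{e:sing}.

For \eqref{e:tail}, use \eqref{e:weil} and \eqref{e:T}, noting that the sum of $j^{-a}$ over the multiples $j>J$ of $t$ is $O_a(J^{1-a}/t)$ when $a>1$.
\end{proof}

We now regroup the sum in \eqref{e:magyar}. Call $(q,\ell)\in\N\times\Z^d$ \emph{essential} if $\ell\notin\varpi^i\Z^d$ whenever $\varpi^i\,\|\,q$ with $i\ge1$. Equivalently, $q$ has the same prime factors as the least denominator of $\ell/q$. Every pair is uniquely of the form $(jq,j\ell)$ with $(q,\ell)$ essential and $(j,q)=1$. In view of \eqref{e:mult}, the sum over $j$ produces the coefficient
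\[
\beta_q=\sum_{(j,q)=1}K(j,0),\qquad|\beta_q|\le\sg .
\]
For $1\le N\le\lambda$, the low part of $a_\lambda$ is defined to be
\[
m_N(\xi)=\sum_{\substack{(q,\ell)\text{ essential}\\ q\le N}}\beta_qK(q,\ell)\,\Phi\Bigl(\frac\lambda N(q\xi-\ell)\Bigr)\ds(\xi-\ell/q).
\]
This function is $\Z^d$-periodic. Let $M_N(x)=\int_{\mathbb T^d}m_N(\xi)e(x\cdot\xi)\,d\xi$ be its kernel, and let $\tau_N(n)$ be the number of positive integers $t\le N$ that divide $n$.

\begin{lemma}\label{l:low}
For all $x\in\Z^d$ we have $|M_N(x)|\lesssim\sg\,\lambda^{-d}N^{1+\epsilon}\,\tau_N(|x|^2-\lambda^2)$.
\end{lemma}

\begin{proof}
Put $n=|x|^2-\lambda^2$. Let $\phi$ be the inverse Fourier transform of $\Phi$, and $\phi_u=u^{-d}\phi(\cdot/u)$. Unfolding the integral gives
\[
M_N(x)=\sum_{q\le N}\beta_q\,c_q^*(x)\,(\phi_{\lambda q/N}*d\sigma_\lambda)(x),\qquad
c_q^*(x)=\sum_{\substack{\ell\in\Z_q^d\\(q,\ell)\text{ essential}}}K(q,\ell)e(x\cdot\ell/q).
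\]
The group $\Z_q^d$ is the product of the groups $\Z_{\varpi^i}^d$ over $\varpi^i\,\|\,q$. On it, $K(q,\cdot)$ is the Fourier transform of the even function $\prod c_{\varpi^i}(|x|^2-\lambda^2)$. The essential $\ell$ are the characters that are nontrivial on every factor, so restricting to them subtracts from each factor its mean:
\[
c_q^*(x)=\prod_{\varpi^i\|q}\bigl(c_{\varpi^i}(n)-K(\varpi^i,0)\bigr).
\]
By \eqref{e:gauss}, each factor is at most $(1+2^{d/2})(\varpi^i,n)$ in size. Thus $|c_q^*(x)|\lesssim q^\epsilon(q,n)$.

A ball of radius $u$ has $\sigma_\lambda$-measure $O((u/\lambda)^{d-1})$, and $\phi$ decays rapidly. So $|\phi_u*d\sigma_\lambda|\lesssim u^{-1}\lambda^{1-d}$, which equals $N/(q\lambda^d)$ for $u=\lambda q/N$. Finally, $\sum_{q\le N}(q,n)/q\le\tau_N(n)(1+\log N)$.
\end{proof}

The next lemma is the main point of this section. No positive power of $\lambda$ multiplies its first term.

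\begin{lemma}\label{l:high}
For $1\le N\le\lambda$,
\[
\|a_\lambda-m_N\|_\infty\lesssim\sg\,N^{\frac{3-d}2}\Bigl(N^{\epsilon-\frac12}+\lambda^\epsilon(N/\lambda)^{\frac12}\Bigr).
\]
\end{lemma}

\begin{proof}
Fix $\xi\in\R^d$. The linear map $v(q,\ell)=(q,\lambda(q\xi-\ell))$ is an isomorphism of $\R^{d+1}$. Call $h=|v(q,\ell)|$ the height of the pair $(q,\ell)$. Since $h/q\le1+\lambda|\xi-\ell/q|$, the bound \eqref{e:weil} gives
\begin{equation}\label{e:w}
w(q,\ell):=|K(q,\ell)\,\ds(\xi-\ell/q)|\lesssim q^\epsilon\rho(q)\,h^{\frac{1-d}2}.
\end{equation}
Let $W(H)$ be the sum of $w$ over the essential pairs with $H/2<h\le H$. We claim that
\begin{equation}\label{e:W}
W(H)\lesssim H^\epsilon\Bigl(H^{\frac{2-d}2}+\lambda^{-1}H^{\frac{5-d}2}\Bigr),\qquad1\le H\le2d\lambda .
\end{equation}

Let $\mathcal P_t$ be the set of essential pairs with $h\le H$ and $t\mid q$. Suppose it is not empty, and let $k$ be the dimension of its linear span.

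If $k=1$, all pairs in $\mathcal P_t$ have the same ratio $\ell/q$. Being essential, their moduli $q\le H$ all have the same set $P$ of prime factors. Therefore
\[
|\mathcal P_t|\le\sum_q(H/q)^\epsilon\le H^\epsilon\prod_{\varpi\in P}(\varpi^\epsilon-1)^{-1}\lesssim H^\epsilon,
\]
as only boundedly many factors of the product exceed one.

If $k\ge2$, let $\Gamma$ be the lattice of rank $k$ generated by $v(\mathcal P_t)$, and let $v(q_i,\ell_i)$, $1\le i\le k$, be a basis. The integer matrix with rows $(q_i,\ell_i)$ has rank $k$, and its first column is nonzero and divisible by $t$. So some $k\times k$ minor containing the first column is a nonzero multiple of $t$. By column operations, the corresponding minor of the matrix with rows $v(q_i,\ell_i)$ is $\pm\lambda^{k-1}$ times this one. Hence $\Gamma$ has covolume at least $t\lambda^{k-1}$. On the other hand, $\Gamma$ contains $k$ independent vectors of length at most $H$. This has two consequences. First, the covolume is at most $H^k$, which forces $H\ge\lambda^{1/2}$. Second, the Voronoi cell of $\Gamma$ lies in a ball of radius $kH$, so comparing volumes gives
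\[
|\mathcal P_t|\lesssim\frac{H^k}{t\lambda^{k-1}}\lesssim\frac{H^2}{t\lambda}.
\]

If $H<\lambda^{1/2}$, only the case $k=1$ occurs, and $\rho(q)\le H^{1/2}$ gives $\sum_{\mathcal P_1}\rho(q)\lesssim H^{1/2+\epsilon}$. If $H\ge\lambda^{1/2}$, then $\lambda^\epsilon\le H^{2\epsilon}$, and \eqref{e:T} gives
\[
\sum_{\mathcal P_1}\rho(q)\le\sum_{t\in\mathcal T,\ t\le H}t^{1/2}|\mathcal P_t|\lesssim H^\epsilon\bigl(H^{1/2}+H^2/\lambda\bigr).
\]
Together with \eqref{e:w}, this proves \eqref{e:W}.

By \eqref{e:mult}, the sum in \eqref{e:magyar} minus $m_N(\xi)$ equals
\[
\sum_{(q,\ell)\text{ essential}}K(q,\ell)\,\ds(\xi-\ell/q)\sum_{(j,q)=1}K(j,0)\,\chi(j,q,\ell),
\]
where
\[
\chi(j,q,\ell)=\one_{jq\le\lambda}\,\Phi(j(q\xi-\ell))-\one_{q\le N}\,\Phi\Bigl(\frac\lambda N(q\xi-\ell)\Bigr).
\]
The function $\chi$ is bounded. It vanishes if $h>d\lambda$, since both terms are zero. It also vanishes if $h\le N/8$ and $j\le\lambda/(8h)$, since both terms are one. So the inner sum is always $O(\sg)$, and by \eqref{e:tail} it is $O(\lambda^\epsilon(h/\lambda)^{(d-3)/2})$ when $h\le N/8$. With $H$ running over $1,2,4,\dots$, we obtain
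\[
|a_\lambda(\xi)-m_N(\xi)|\lesssim\lambda^{\frac{3-d}2+\epsilon}+\sg\sum_{N/8<H\le2d\lambda}W(H)+\lambda^\epsilon\sum_{H\le N}W(H)(H/\lambda)^{\frac{d-3}2}.
\]
By \eqref{e:W}, the last term is $O(\lambda^{(3-d)/2+\epsilon})$, and the first sum is
\[
O\Bigl(N^{\frac{2-d}2+\epsilon}+\lambda^{\epsilon-1}N^{\frac{5-d}2}+\lambda^{\frac{3-d}2+\epsilon}\Bigr).
\]
The lemma follows, because $N/\lambda$ and $(N/\lambda)^{(d-3)/2}$ are at most $(N/\lambda)^{1/2}$.
\end{proof}

We combine the two lemmas into an estimate for sets.

\begin{proposition}\label{p:dense}
Let $0<\eta<\frac14$ and $1\le N\le\lambda^{1-2\eta}$. If $E,F$ lie in a cube of side $3\lambda$, then
\[
\frac{I(E,F)}{|\Sl|\lambda^d}\lesssim N^{1+\epsilon}D^{1-\epsilon}+N^{\frac{3-d}2}\Bigl(N^{\epsilon-\frac12}+\lambda^\epsilon(N/\lambda)^{\frac12}\Bigr)D^{\frac12}.
\]
\end{proposition}

\begin{proof}
We may assume that $\lambda$ is large. Let $\nu(x)$ be the number of $(y,z)\in E\times F$ with $z-y=x$. Then $\|\nu\|_1=X$, $\|\nu\|_\infty\le X^{1/2}$, and $\nu$ is supported in $B=\{|x|\le3\sqrt d\,\lambda\}$. By Plancherel's theorem,
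\begin{equation}\label{e:split}
\lambda^{2-d}I(E,F)\le\sum_x|M_N(x)|\nu(x)+\|a_\lambda-m_N\|_\infty X^{1/2}.
\end{equation}
By Lemma~\ref{l:low}, the points $x\in\Sl$ contribute at most $C\sg\lambda^{-d}N^{2+\epsilon}I(E,F)$ to the sum. Since $\sg\lesssim\lambda^\epsilon$ and $N\le\lambda^{1-2\eta}$, this is less than half of the left side, and we absorb it.

For the other points, fix an integer $k\ge2$. For every $Y\ge1$,
\[
\sum_{0<|n|\le Y}\tau_N(n)^{2k}\le\sum_{t_1,\dots,t_{2k}\le N}\frac{2Y}{\operatorname{lcm}(t_1,\dots,t_{2k})}\le2Y\sum_{t\le N^{2k}}\frac{\tau(t)^{2k}}t\lesssim YN^\epsilon .
\]
The number $R_d(i)$ of representations of $i$ as a sum of $d$ squares satisfies $\sum_{0\le i\le Y}R_d(i)^2\lesssim Y^{d-1}$. For $d\ge5$ this follows from $R_d(i)\lesssim i^{d/2-1}$. For $d=4$ it follows from $R_4(i)\le8i\sum_{t\mid i}t^{-1}$ on expanding the square. Take $Y\simeq\lambda^2$ and apply the Cauchy--Schwarz inequality to get
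\[
\sum_{x\in B\setminus\Sl}\tau_N(|x|^2-\lambda^2)^k\lesssim\lambda^dN^\epsilon .
\]
As $\|\nu\|_{k'}\le X^{1-1/(2k)}$, Lemma~\ref{l:low} and H\"older's inequality yield
\[
\sum_{x\notin\Sl}|M_N(x)|\nu(x)\lesssim\sg\lambda^{-d}N^{1+\epsilon}\lambda^{d/k}X^{1-\frac1{2k}}=\sg\lambda^dN^{1+\epsilon}D^{1-\frac1{2k}}.
\]
Take $k$ large, insert this and Lemma~\ref{l:high} into \eqref{e:split}, and use \eqref{e:sing}.
\end{proof}

\section{Incidences}\label{s:inc}

In this section $d\ge3$ and $\lambda^2\in\N$. We begin with a known count \cite[Lemma 4]{HZ}, and supply the short proof.

\begin{lemma}\label{l:flat}
Let $V\subset\R^d$ be an affine subspace of dimension $j\ge2$, and let $y\in\Z^d$. Then $|V\cap(y+\Sl)|\lesssim\lambda^{j-2+\epsilon}$, uniformly in $V$ and $y$.
\end{lemma}

\begin{proof}
Fixing $j-2$ suitable coordinates, in $O(\lambda^{j-2})$ ways, reduces matters to counting lattice points on a circle of radius at most $\lambda$. We may assume the circle contains three lattice points $x_0,x_0+u,x_0+v$. Put $\Delta=|u|^2|v|^2-(u\cdot v)^2\in\N$. By Cramer's rule, the center $c$ satisfies $2\Delta c\in\Z^d$. The vector $u'=|u|^2v-(u\cdot v)u$ is orthogonal to $u$, and $|u'|^2=\Delta|u|^2$. For a lattice point $x$ on the circle, let $z=2\Delta(x-c)$. The integers $z\cdot u'$ and $z\cdot u$ determine $x$, and
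\[
(z\cdot u')^2+\Delta(z\cdot u)^2=\Delta|u|^2|z|^2=:n .
\]
The positive integer $n$ is independent of $x$, and $n\lesssim\lambda^{O(1)}$. The field $\mathbb Q(\sqrt{-\Delta})$ has at most $6\tau(n)\lesssim\lambda^\epsilon$ algebraic integers of norm $n$.
\end{proof}

Call $y\in E$ and $z\in F$ \emph{neighbors} if $|y-z|=\lambda$. We use the following special cases of \cite[Theorems 1.1 and 1.2]{FPSSZ}.

\begin{prior}[Fox, Pach, Sheffer, Suk, Zahl]\label{t:F}
Let $E,F\subset\R^d$ be finite, and fix integers $s,k\ge2$.
\begin{enumerate}
\item[(a)] If no $k$ points of $E$ have $k$ common neighbors in $F$, then
\[
I(E,F)\lesssim(|E||F|)^{\frac d{d+1}+\epsilon}+|E|+|F|.
\]
\item[(b)] If no $s$ points of $E$ have $k$ common neighbors in $F$, then
\[
I(E,F)\lesssim|E|^{\frac{(d-1)s}{ds-1}+\epsilon}|F|^{\frac{d(s-1)}{ds-1}}+|E|+|F|.
\]
\end{enumerate}
The constants depend only on $d,s,k,\epsilon$.
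\end{prior}

Subsets of the lattice need not satisfy these hypotheses, but sufficiently thin random subsets do.

\begin{proposition}\label{p:inc}
Let $E,F\subset\Z^d$ lie in a cube $Q$ of side $3\lambda$, with $|E|\le|F|$. Then $I(E,F)\lesssim\lambda^\epsilon(Z+|F|)$, where
\[
Z=X^{\frac7{10}}\quad(d=3),\qquad Z=X^{\frac{17}{22}}\quad(d=4),\qquad Z=\lambda^{\frac{d-4}{d+1}}X^{\frac d{d+1}}\quad(d\ge5).
\]
\end{proposition}

\begin{proof}
We may assume that $E$ is not empty and $\lambda>1$. We use the following observation. Consider $O(\lambda^{O(1)})$ sets, each with $O(\lambda^{\alpha+\epsilon})$ points, and keep every point independently with probability $\lambda^{-\alpha-2\epsilon}$. The probability that some set keeps $k$ or more points is $O(\lambda^{O(1)-k\epsilon})$. We fix $k=k(d,\epsilon)\ge3$ so that this is $O(\lambda^{-4d})$.

Let $d\ge5$, and take $\alpha_1,\alpha_2\ge0$ with $\alpha_1+\alpha_2=d-4$. Form independent random sets $E'\subset E$ and $F'\subset F$ by keeping points with probabilities $\pi_1=\lambda^{-\alpha_1-2\epsilon}$ and $\pi_2=\lambda^{-\alpha_2-2\epsilon}$. Suppose $k$ points of $E'$ have $k$ common neighbors in $F'$. Let $V_1$ and $V_2$ be the affine hulls of the two $k$-tuples. If $y,y'$ belong to the first tuple and $z,z'$ to the second, then $(y-y')\cdot(z-z')=0$. So $\dim V_1+\dim V_2\le d$. Both dimensions are at least two, since a line meets a sphere at most twice. Thus $2\le\dim V_i\le\alpha_i+2$ for some $i$.

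The $i$th tuple then lies in a set $V\cap(x+\Sl)$, where $x\in Q\cap\Z^d$, and $V$ is spanned by lattice points of $Q$ and has dimension between $2$ and $\alpha_i+2$. There are $O(\lambda^{O(1)})$ such sets, and by Lemma~\ref{l:flat} each has $O(\lambda^{\alpha_i+\epsilon})$ points. By the observation, Theorem~\ref{t:F}(a) applies to $E',F'$ outside an event of probability $O(\lambda^{-4d})$. On that event we use $I(E',F')\lesssim\lambda^{2d}$. Taking expectations and applying Jensen's inequality,
\[
\pi_1\pi_2I(E,F)\lesssim(\pi_1\pi_2X)^{\frac d{d+1}+\epsilon}+\pi_1|E|+\pi_2|F|+\lambda^{-2d}.
\]
After renaming $\epsilon$, this gives
\[
I(E,F)\lesssim\lambda^\epsilon\bigl(Z+\lambda^{\alpha_2}|E|+\lambda^{\alpha_1}|F|\bigr).
\]
Choose $\alpha_1$ so that $\lambda^{2\alpha_1}=\max\{1,\lambda^{d-4}|E|/|F|\}$. Each of the last two terms is then at most $\max\{|F|,(\lambda^{d-4}X)^{1/2}\}$. If $X\ge\lambda^{d-4}$, we have $(\lambda^{d-4}X)^{1/2}\le Z$. If $X<\lambda^{d-4}$, we have $I(E,F)\le X\le Z$ directly.

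Now let $d\in\{3,4\}$ and $s=d-1$. If $s$ distinct points have a common neighbor, they are affinely independent. Their common neighbors then lie in a plane, and number $O(\lambda^\epsilon)$ by Lemma~\ref{l:flat}. Keep all of $E$, and keep each point of $F$ with probability $\lambda^{-2\epsilon}$. The same argument, with Theorem~\ref{t:F}(b), gives the main term $|E|^{4/5}|F|^{3/5}$ for $d=3$ and $|E|^{9/11}|F|^{8/11}$ for $d=4$. These are at most $Z$ because $|E|\le|F|$.
\end{proof}

\section{Proof}\label{s:proof}

We first reduce the main theorem to the estimate for sets. Both statements are trivial for bounded $\lambda$, so we assume throughout that $\lambda$ is large in terms of $d$.

\begin{proof}[Proof of Theorem~\ref{t:main}, assuming Theorem~\ref{t:sets}]
The three lower bounds in \eqref{e:main} come from the indicators of the ball of radius $2\lambda$, of $\Sl$, and of a point. In the first case $A_\lambda f=1$ on the ball of radius $\lambda$. In the second $A_\lambda f(0)=1$. In the third $\|A_\lambda f\|_r=|\Sl|^{-1/r'}$.

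For the upper bound we work at the exponent where the three terms agree. Define $\theta$ by
\[
|\Sl|^\theta=\lambda^{d(2\theta-1)}.
\]
By \eqref{e:sing}, $\theta\to\frac d{d+2}$ as $\lambda\to\infty$. Since $D\lesssim1$, we may decrease $\delta$, and so assume $\delta\le\frac1{d+2}$ and $|\theta-\frac d{d+2}|\le\delta/2$. Then $\theta$ stays in a compact subset of $(\frac12,1)$. We will show that
\begin{equation}\label{e:vertex}
|\langle A_\lambda f,g\rangle|\lesssim|\Sl|^{-\theta}\|f\|_{1/\theta}\|g\|_{1/\theta}.
\end{equation}

Suppose first that $f,g\ge0$ have norm one in $\ell^{1/\theta}$ and are supported in a cube of side $3\lambda$. List the lattice points of the cube in decreasing order of $f$. For $j\ge0$, let $E_j$ consist of those with position in $[2^j,2^{j+1})$. Then $|E_j|\le2^j$, and $f\le2^{-j\theta}$ on $E_j$. Only indices with $2^j\lesssim\lambda^d$ occur. Define $F_k$ from $g$ in the same way. By Theorem~\ref{t:sets},
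\begin{align*}
|\Sl|\langle A_\lambda f,g\rangle&\le\sum_{j,k}2^{-(j+k)\theta}I(E_j,F_k)\\
&\lesssim\sum_{j,k}2^{-(j+k)\theta}\bigl(\min\{2^k,|\Sl|2^j\}+\min\{2^j,|\Sl|2^k\}\bigr)\\
&\qquad+|\Sl|\lambda^{d(1-2\theta)}\sum_{2^j,2^k\lesssim\lambda^d}\bigl(2^{j+k}\lambda^{-2d}\bigr)^{\delta/2}.
\end{align*}
The last line is $O(|\Sl|^{1-\theta})$, by the definition of $\theta$. For the first minimum, summing over $k$ leaves $O(|\Sl|^{1-\theta}2^{j(1-2\theta)})$, which is summable in $j$. The second minimum is symmetric. This proves \eqref{e:vertex} in the local case.

In general, tile $\R^d$ by cubes $Q$ of side $\lambda$. Then
\[
|\langle A_\lambda f,g\rangle|\le\sum_Q\langle A_\lambda(|f|\one_Q),|g|\one_{3Q}\rangle\lesssim|\Sl|^{-\theta}\sum_Q\|f\one_Q\|_{1/\theta}\|g\one_{3Q}\|_{1/\theta}.
\]
As $1/\theta\le2$, the Cauchy--Schwarz inequality and the bounded overlap of the cubes $3Q$ give \eqref{e:vertex}.

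Use the coordinates $(1/p,1/r')$. The norm of $A_\lambda$ is $1$ at $(1,0)$ and $(0,1)$, it is $|\Sl|^{-1}$ at $(1,1)$, and it is $O(|\Sl|^{-\theta})$ at $(\theta,\theta)$. The last point divides the triangle $\{p\le r\}$ into three triangles. On the one with base $(1,0),(0,1)$, the Riesz--Thorin theorem gives the bound $\lambda^{-d(1/p-1/r)}$. On the one with base $(0,1),(1,1)$ it gives $|\Sl|^{-1/p}$, and on the third it gives $|\Sl|^{-1/r'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sets}]
We may assume that $E$ is not empty. If $D\ge1$, the bound $I(E,F)\le|\Sl||E|\le|\Sl|\lambda^dD^{1/2}$ suffices, so let $D<1$. Set $b=6$ if $d=4$, and $b=d+2/d$ if $d\ge5$.

\smallskip
\emph{Large sets: $X\ge\lambda^b$.} We have $(d-2)(2d-b)<(d+2)(d-3)$. Indeed, this reads $4<6$ for $d=4$, and is equivalent to $4+4/d<d$ for $d\ge5$. Fix $0<\eta<\frac14$ with
\[
\frac{(d-2)(2d-b)}{(d+2)(d-3)}\le1-2\eta,
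\]
and put
\[
N=D^{-\gamma},\qquad\gamma=\frac{d-2}{(d+2)(d-3+\eta)}.
\]
Since $D\ge\lambda^{b-2d}$, we have $1\le N\le\lambda^{1-2\eta}$. For $\epsilon\le2\eta^2$,
\[
N^{\epsilon-\frac12}\le N^{-\eta},\qquad\lambda^\epsilon(N/\lambda)^{\frac12}\le\lambda^{\epsilon-\eta}\le N^{-\eta}.
\]
Proposition~\ref{p:dense} therefore gives
\[
\frac{I(E,F)}{|\Sl|\lambda^d}\lesssim D^{1-\gamma-\epsilon}+D^{\frac12+\frac\gamma2(d-3+2\eta)}.
\]
Now $\gamma<\frac2{d+2}$, because $d\ge4$ and $\eta>0$. Also $\gamma(d-3+2\eta)>\frac{d-2}{d+2}$. So for small $\epsilon$ both exponents exceed $\frac d{d+2}$, and \eqref{e:sets} follows.

\smallskip
\emph{Small sets: $X<\lambda^b$.} Write
\[
U=\min\{|F|,|\Sl||E|\},\qquad T=\lambda^{2d-2}D^{\frac d{d+2}}=\lambda^{\frac{2(d-2)}{d+2}}X^{\frac d{d+2}}.
\]
Since $D\ge\lambda^{-2d}$ and $|\Sl|\gtrsim\lambda^{d-2}$, it is enough to find $c=c(d)>0$ with
\begin{equation}\label{e:goal}
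I(E,F)\lesssim U+\lambda^{-c}T .
\end{equation}

Suppose $|E|\ge\lambda^{1/4}$. Proposition~\ref{p:inc} and the bound $I(E,F)\le|\Sl||E|$ give $I(E,F)\lesssim\lambda^\epsilon(Z+U)$. Both terms are smaller than $T$ by a power of $\lambda$. For the first,
\begin{align*}
Z/T&=(X^7\lambda^{-44})^{\frac1{66}}\le\lambda^{-\frac1{33}}&&(d=4),\\
Z/T&=(X^d\lambda^{-d^2-4})^{\frac1{(d+1)(d+2)}}\le\lambda^{-\frac2{(d+1)(d+2)}}&&(d\ge5).
\end{align*}
For the second,
\[
U\le|F|^{\frac d{d+2}}(|\Sl||E|)^{\frac2{d+2}}\lesssim\lambda^\epsilon|E|^{-\frac{d-2}{d+2}}T\le\lambda^{\epsilon-\frac1{12}}T .
\]
This proves \eqref{e:goal} in this case.

Suppose $|E|<\lambda^{1/4}$. The common neighbors of two distinct points lie in a hyperplane, so there are $O(\lambda^{d-3+\epsilon})$ of them by Lemma~\ref{l:flat}. If $n(z)$ is the number of neighbors of $z$ in $E$, then
\[
I(E,F)\le\sum_{z\in F}\bigl(1+n(z)(n(z)-1)\bigr)\lesssim|F|+|E|^2\lambda^{d-3+\epsilon}\lesssim|F|+\lambda^{d-\frac94}.
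\]
We also have $I(E,F)\le|\Sl||E|$ and $I(E,F)\le X$. Hence
\[
I(E,F)\lesssim U+\min\{X,\lambda^{d-\frac94}\}\le U+X^{\frac d{d+2}}\bigl(\lambda^{d-\frac94}\bigr)^{\frac2{d+2}}=U+\lambda^{-\frac1{2(d+2)}}T,
\]
which is \eqref{e:goal}.
\end{proof}

\section{Complements to the Main Theorems}\label{s:comp}

\subsection*{The other radii in dimension four}
Let $d=4$ and $4\mid\lambda^2$. The map
\[
Lx=(x_1+x_2,\,x_1-x_2,\,x_3+x_4,\,x_3-x_4)
\]
injects $\mathbb S_{\lambda/\sqrt2}$ into $\Sl$. By Jacobi's theorem the two sets have the same size, so $\Sl=L\mathbb S_{\lambda/\sqrt2}$. Thus $A_\lambda$ acts as $A_{\lambda/\sqrt2}$ on each coset of $L\Z^4$, and for $p\le r$ the two operators have the same norm. Iterating, \eqref{e:main} holds with $\lambda$ replaced by the largest number $2^{-i/2}\lambda$, $i\in\N$, that belongs to $\Lambda_4$.

\subsection*{The exponent for dense sets}
Let $d\ge4$ and $\lambda^{-d/2}\le D\le1$. Take $N=D^{-1/d}\le\lambda^{1/2}$ in Proposition~\ref{p:dense}. Then $\lambda^\epsilon(N/\lambda)^{1/2}\le N^{2\epsilon-1/2}$, and we find
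\[
I(E,F)\lesssim|\Sl|\,\lambda^dD^{\frac{d-1}d-\epsilon}.
\]
The exponent $\frac{d-1}d$ cannot be increased. To see this, let $\lambda=t\mu$, with $t$ an odd prime and $\mu\in\Lambda_d$ large. Let $E=F$ be the set of points of $t\Z^d$ in a cube of side $3\lambda$. Then $D\simeq t^{-2d}$ and $I(E,F)\gtrsim\mu^d|\mathbb S_\mu|\simeq|\Sl|\lambda^dt^{2-2d}$.

\subsection*{Dimension three}
Here the error term in \eqref{e:magyar} has no decay, and we do not obtain the analog of Theorem~\ref{t:main}. The geometric argument alone gives
\[
|\Sl|^{-1/p}\le\|A_\lambda\|_{p\to p'}\lesssim\lambda^\epsilon|\Sl|^{-1/p},\qquad1\le p\le\tfrac85,
\]
whenever $\Sl\ne\emptyset$. Indeed, for $|E|\le|F|$, Proposition~\ref{p:inc} and $I(E,F)\le|\Sl||E|$ give
\[
I(E,F)\lesssim\lambda^\epsilon\bigl(X^{\frac7{10}}+|F|\bigr)^{\frac58}\bigl(|\Sl||E|\bigr)^{\frac38}\lesssim\lambda^\epsilon|\Sl|^{\frac38}X^{\frac58}.
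\]
The summation over level sets and cubes in \S\ref{s:proof} now costs $O(\log^22\lambda)$, and gives the case $p=\frac85$. The rest follows by interpolation with $p=1$. The value suggested by Theorem~\ref{t:main} is $\frac53$ in place of $\frac85$, and we leave this open.

\end{document}
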